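\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\slh}{\widehat{\mathfrak{sl}}_2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Va}{V_{\mathrm{aff}}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sg}{\mathrm{s}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ot}{\otimes}
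\newcommand{\ep}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\Lm}{\Lambda}

\title{Peter--Weyl type decomposition for level 0 tensor products of
$U_q(\slh)$ and completeness of the particle states of the XXZ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The crystal base of the level 0 part of the modified quantum algebra
$\widetilde U_q(\slh)$ is assembled from the tensor products
$V(\lm)\ot V(-\mu)$, where $\lm$ and $\mu$ are dominant integral weights of a
common level $k$ (\cite{L}, \cite{K}). The same modules serve as the space of
states of the antiferromagnetic XXZ chain ($k=1$, \cite{DFJMN}) and of its spin
$k/2$ analogue (\cite{IIJMNT}). Those papers conjecture that, for $-1<q<0$, the
completed tensor product is made of particles of spin $1/2$, with the RSOS
multiplicities predicted by Reshetikhin \cite{R}. Jimbo and Miwa
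\cite[Ch.~7]{JM} gave the level 1 conjecture a sharp form: the states created
from the vacuum by type II vertex operators resolve the identity. This is the
hypothesis behind the form factor expansions of the model.

At $q=0$ the picture is well understood. The crystals were analysed in
\cite{DFJMN}, \cite{IIJMNT} and \cite{NY}. Nakashima classified the connected
components for the level 0 part of $\widetilde U_q(\slh)$ (\cite{N1}) and
deduced its crystallized Peter--Weyl type decomposition (\cite{N2}). Beck and
Nakajima \cite{BN} extended this to all affine types. These results do not
decide what happens at a given $q\ne0$, where there might be bound states, or
vectors orthogonal to all states with finitely many particles. We know of no
earlier proof that neither occurs. In this paper we prove the conjecture for
every level $k$ and every real $q$ with $0<|q|<1$. The Hilbert space tensor
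product decomposes as
\[
\overline{V(\lm)\ot V(-\mu)}\;\cong\;
\bigoplus_{n\ge0}\int^{\oplus}_{C_n}
V_{z_1}\ot\cdots\ot V_{z_n}\ot\C^{\cP_n}\,dz .
\]
Here $V_z$ is the two-dimensional evaluation module, $C_n$ is a fundamental
domain for the symmetric group on the torus $|z_1|=\cdots=|z_n|=1$, and $\cP_n$
is the set of level $k$ RSOS paths of length $n$ joining $\lm$ and $\mu$. The
isomorphism is given explicitly by type II vertex operators
(Theorem~\ref{main}). For $k=1$ it is the completeness relation of Jimbo and
Miwa (Corollary~\ref{JMcor}). We work with the space of states as defined in
\cite{DFJMN}, and do not discuss its derivation from finite chains.

The key point is that the Fourier modes of type II vertex operators are
\emph{bounded} operators. We derive this from a sum rule with positive terms.
It allows us to use the double commutant theorem and the spectral theorem in
place of Bethe ansatz or estimates of multiple integrals. The idea of
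generating the algebra of a half space by operators which create one particle
from the vacuum comes from the work of Schroer \cite{S} and Lechner \cite{Le} on
integrable field theories.

Section 2 collects what we need about unitary modules. Section 3 reviews the
space of states and the vertex operators, and defines the particle number.
In Section 4 we give three criteria and show that they imply the decomposition.
In Section 5 we verify the criteria and write down the explicit form of the
decomposition.

\section{Unitary modules}

\subsection{Definition of $U_q(\slh)$}

Throughout, $q$ is real and $0<|q|<1$. Let $U$ be the $\C$-algebra generated by
$e_i,f_i$ and commuting elements $t_i^{\pm1}$ ($i=0,1$), subject to the Serre
relations and
\[
t_ie_jt_i^{-1}=q^{a_{ij}}e_j,\qquad t_if_jt_i^{-1}=q^{-a_{ij}}f_j,\qquad
[e_i,f_j]=\delta_{ij}\frac{t_i-t_i^{-1}}{q-q^{-1}},
\]
where $a_{00}=a_{11}=2$ and $a_{01}=a_{10}=-2$. We use the comultiplication
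\[
\Delta(e_i)=e_i\ot t_i^{-1}+1\ot e_i,\qquad
\Delta(f_i)=f_i\ot1+t_i\ot f_i,\qquad \Delta(t_i)=t_i\ot t_i .
\]
It commutes with the antilinear anti-involution $\dagger$ given by
\[
e_i^\dagger=q^{-1}t_i^{-1}f_i,\qquad f_i^\dagger=q^{-1}t_ie_i,\qquad
t_i^\dagger=t_i .
\]
Let $U_i$ be the subalgebra generated by $e_i,f_i,t_i^{\pm1}$, and let $U_{[0]}$
be the centralizer of $t_1$.

\medskip\noindent{\sl Remark.}
The elements $f_i^\dagger,e_i^\dagger,t_i$ satisfy the relations and
comultiplication formulas of the generators $e_i,f_i,t_i$ of \cite{DFJMN} and
\cite{JM}. So the results of these references apply to our Hopf algebra.

\subsection{Definition of unitary modules}

Inner products are linear in the first variable. We write $\T$ for the unit
circle and $dz$ for the Haar probability measure on $\T^n$.

\begin{df}
A $U$-module with an inner product is \emph{unitary} if
$(Xx,y)=(x,X^\dagger y)$ for all $X\in U$. A vector has \emph{weight} $j\in\Z$
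if $t_1$ acts on it by $q^j$. A module has \emph{level 0} if $t_0t_1$ acts as
the identity.
\end{df}

Tensor products of unitary modules are unitary.

\begin{ex}
\begin{enumerate}
\item Let $V$ have the orthonormal basis $v_+,v_-$. For $z\in\C^\times$, the
module $V_z$ is $V$ with $t_1v_\pm=t_0^{-1}v_\pm=q^{\pm1}v_\pm$ and
\[
e_1v_-=v_+,\qquad f_1v_+=v_-,\qquad e_0v_+=zv_-,\qquad f_0v_-=z^{-1}v_+,
\]
the other values being 0. It is unitary for $z\in\T$. The same formulas define
$\Va=\C[z^{\pm1}]\ot V$. For $z=(z_1,\dots,z_n)$ we put
$W(z)=V_{z_1}\ot\cdots\ot V_{z_n}$.
\item For a dominant integral weight $\lm$, the irreducible highest weight
module $V(\lm)$ is unitary (\cite{ZG}; the case $q<0$ reduces to $q>0$ by
changing signs of the $e_i$ and $t_i$). It is graded by the \emph{degree},
which counts the $f_0$'s applied to the highest weight vector, and by the
\emph{height} $D$, which counts all the $f_i$'s. The graded pieces are
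finite-dimensional.
\item The lowest weight module $V(-\lm)$ is the conjugate space
$\{y^\vee\mid y\in V(\lm)\}$, with $e_iy^\vee=(f_iy)^\vee$,
$f_iy^\vee=(e_iy)^\vee$ and $t_iy^\vee=(t_i^{-1}y)^\vee$. It is unitary.
\end{enumerate}
\end{ex}

\subsection{Modules with bounded weights}

Let $R_n$ be the ring of symmetric Laurent polynomials in $z_1,\dots,z_n$. For
$X\in U_{[0]}$ define $\sigma_X$ by
$Xv_+^{\ot n}=\sigma_X(z)v_+^{\ot n}$ in $W(z)$.

\begin{thm}[\cite{CP1}, \cite{CP2}]\label{CP}
\begin{enumerate}
\item If $z_i\ne q^2z_j$ for all $i,j$, then $W(z)$ is irreducible, and its
isomorphism class does not depend on the order of the $z_j$.
\item The map $X\mapsto\sigma_X$ sends $U_{[0]}$ onto $R_n$. If $M$ is a level 0
module with weights in $[-n,n]$, then $U_{[0]}$ acts on the weight space $M_n$
through this map.
\end{enumerate}
\end{thm}

Part (ii) is the description of the top weight space of the global Weyl module
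by the coefficients of the Drinfeld polynomial. Its proof needs only that $q$
is not a root of unity.

\begin{df}
A \emph{Hilbert module of order $n$} is a separable Hilbert space $M$ which is a
unitary level 0 module, on which $U$ acts by bounded operators, and whose
weights lie in $[-n,n]$. It is \emph{pure} if $UM_n$ is dense in $M$.
\end{df}

Since $W(z)$ is unitary for $z\in\T^n$, we have
$\sigma_{X^\dagger}(z)=\overline{\sigma_X(1/\bar z)}$. So $R_n$ acts on $M_n$ by
commuting normal operators. They have a joint spectral measure $\Pi$ on
$(\C^\times)^n/\mathfrak S_n$, and a bounded $R_n$-linear map between two such
spaces intertwines the spectral measures. Note that
\begin{equation}\label{omega}
\omega_n=z_1\cdots z_n\ \text{ acts on $M_n$ as a unitary operator.}
\end{equation}
We put $T_n=\T^n/\mathfrak S_n$. By a \emph{chamber} we mean
\[
C_n=\{z\in\T^n\mid 0<\arg z_1<\cdots<\arg z_n<2\pi\}
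\]
or one of its $n!$ images under $\mathfrak S_n$. By Theorem~\ref{CP}(i), a direct
integral $\int^\oplus_{C_n}W(z)\ot\cM(z)\,dz$ is pure for any measurable field of
Hilbert spaces $\cM(z)$.

\begin{lem}\label{pure}
Let $M$ and $M'$ be Hilbert modules of order $n$.
\begin{enumerate}
\item If $L\subset M_n$ is a closed $R_n$-submodule, then the weight $n$ space of
$\overline{UL}$ is $L$. Orthogonal submodules $L$ generate orthogonal
$U$-modules.
\item If $M$ is pure, a submodule of $M$ in which the weight $n$ does not occur
is zero.
\item If $M$ and $M'$ are pure, an $R_n$-linear unitary $M_n\to M'_n$ extends to
a $U$-linear unitary $M\to M'$.
\item The weight $n+1$ space of $\Va\ot M$ is $\C[z^{\pm1}]\ot M_n$, and $R_{n+1}$
acts on it through the inclusion $R_{n+1}\subset\C[z^{\pm1}]\ot R_n$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\eta,\eta'\in M_n$ we have $(X\eta,Y\eta')=(\sigma\eta,\eta')$, where
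$\sigma\in R_n$ is the image of the $U_{[0]}$-component of $Y^\dagger X$. This
gives (i) and (iii). A submodule as in (ii) is orthogonal to $M_n$, hence to
$UM_n$. For (iv), note that only the component of $\Delta(X)$ in
$U_{[0]}\ot U_{[0]}$ acts nontrivially on $z^mv_+\ot\eta$.
\end{proof}

\section{The space of states and vertex operators}

\subsection{The space of states and the particle number}

Fix $k\ge1$. For $0\le a\le k$ put $\lm_a=(k-a)\Lm_0+a\Lm_1$ and $H_a=V(\lm_a)$,
with highest weight vector $u_a$ of norm 1. Let $H=\bigoplus_aH_a$, and let a
bar denote Hilbert space completion.

We identify $x\ot y^\vee\in V(\lm_a)\ot V(-\lm_b)$ with the rank one operator
$|x\rangle\langle y|$. The completed tensor product then becomes the space
$\cF_{ab}$ of Hilbert--Schmidt operators $\overline H_b\to\overline H_a$. We fix
$b$ and put $\cF=\bigoplus_a\cF_{ab}$. There are inclusions
\[
\cF^{\fin}\subset\cF\subset\widehat\cF,
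\]
where $\cF^{\fin}$ is the sum of the algebraic tensor products and
$\widehat\cF$ is the space of all block matrices with respect to the degree.
The action of $U$ extends to $\widehat\cF$ by
\begin{equation}\label{action}
\begin{gathered}
e_i\cdot A=e_iAt_i+q^{-1}At_ie_i,\qquad
f_i\cdot A=f_iA+q^{-1}t_iAt_i^{-1}f_i,\\
t_i\cdot A=t_iAt_i^{-1},
\end{gathered}
\end{equation}
and $(X\cdot A,A')=(A,X^\dagger\cdot A')$ for $A\in\widehat\cF$ and
$A'\in\cF^{\fin}$. The module $V(\lm_a)\ot V(-\lm_b)$ is generated by
$|u_a\rangle\langle u_b|$ (\cite{L}).

The \emph{vacuum} is the operator $\Omega_b=(-q)^D$ on $H_b$. It is
Hilbert--Schmidt, because the principal character of $H_b$ converges in the unit
disc. By \eqref{action} it is $U$-invariant.

\begin{df}
Let $\cF_{\le n}$ be the set of $A\in\cF$ such that every element of $U\cdot A$
lies in $\cF$ and has no component of weight outside $[-n,n]$. The
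\emph{$n$-particle space} $\cF^{(n)}$ is the orthogonal complement of
$\cF_{\le n-1}$ in $\cF_{\le n}$, where $\cF_{\le-1}=0$. Let $\cE_n$ be the
weight $n$ space of $\cF_{\le n}$. We put
$\cF^{(n)}_{ab}=\cF^{(n)}\cap\cF_{ab}$ and $\cE_n^a=\cE_n\cap\cF_{ab}$.
\end{df}

\begin{lem}\label{filt}
$\cF_{\le n}$ is a Hilbert module of order $n$, and $\cF^{(n)}$ is pure with weight
$n$ space $\cE_n$. The orthogonal projection $\pr_n$ onto $\cF^{(n)}$ is
$U$-linear on $\cF^{\fin}$.
\end{lem}

\begin{proof}
For each $i$, the space $\cF^{\fin}$ is an orthogonal sum of finite-dimensional
irreducible $U_i$-modules, and $\widehat\cF$ is their direct product. An element
of $\cF_{\le n}$ has no component in a summand of dimension greater than $n+1$.
So the generators act boundedly on $\cF_{\le n}$, with the correct adjoints. It
follows that $\cF_{\le n}$ is closed. The orthogonal complement of $U\cE_n$ in
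$\cF_{\le n}$ is a submodule without the weight $n$, hence without the weight
$-n$. So it is contained in $\cF_{\le n-1}$, and the opposite inclusion is
clear. Finally, for $A'\in\cF^{\fin}$ and $A\in\cF^{(n)}$ we have
$(X\cdot A',A)=(A',X^\dagger\cdot A)=(X\cdot\pr_nA',A)$.
\end{proof}

\subsection{Type II vertex operators}

\begin{df}
A \emph{tensor operator of order $n$} from $H_{a'}$ to $H_a$ is a $U$-linear map
$\Va^{\ot n}\ot H_{a'}\to H_a$, written $v\ot x\mapsto B(v)x$, such that
$B(z_1^{m_1}\cdots z_n^{m_n}v)$ lowers the degree by $m_1+\cdots+m_n$ for
$v\in V^{\ot n}$. A \emph{vertex operator} is a tensor operator $\Psi$ of order 1.
Its \emph{modes} are $\Psi_{\ep,m}=\Psi(z^mv_\ep)$, and we put
$\Psi_\ep(z)=\sum_m\Psi_{\ep,m}z^{-m}$.
\end{df}

The $U$-linearity means that
\begin{equation}\label{inter}
\begin{gathered}
e_iB(v)=B(e_iv)t_i^{-1}+B(v)e_i,\qquad f_iB(v)=B(f_iv)+B(t_iv)f_i,\\
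t_iB(v)=B(t_iv)t_i .
\end{gathered}
\end{equation}
Orders add under composition. By \eqref{action} and \eqref{inter}, left
multiplication by $B$ is a $U$-linear map
$\Va^{\ot n}\ot\widehat\cF\to\widehat\cF$. In particular
$v\mapsto B(v)\Omega_{a'}$ is $U$-linear.

\begin{lem}\label{adj}
If $\Psi$ is a vertex operator from $H_{a'}$ to $H_a$, then
\begin{equation}\label{circ}
\Psi^\circ_{-,m}=q^{-2m}\Psi_{+,-m}^\dagger,\qquad
\Psi^\circ_{+,m}=-q^{-2m-1}\Psi_{-,-m}^\dagger
\end{equation}
defines a vertex operator $\Psi^\circ$ from $H_a$ to $H_{a'}$.
\end{lem}

\begin{proof}
Let $\iota$ be the antilinear bijection of $\Va$ with
$\iota(z^mv_+)=q^{-2m}z^{-m}v_-$ and $\iota(z^mv_-)=-q^{1-2m}z^{-m}v_+$. Then
\eqref{circ} says that $\Psi^\circ(\iota v)=\Psi(v)^\dagger$. One checks that
$t_i\iota=\iota t_i^{-1}$, $f_i\iota=-q\iota e_i$ and
$e_i\iota=-q^{-1}\iota f_i$. With these identities, the adjoints of the relations
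\eqref{inter} for $\Psi$ are the relations \eqref{inter} for $\Psi^\circ$.
\end{proof}

We write $(x;q^4)_\infty=\prod_{j\ge0}(1-q^{4j}x)$ and
\[
\gamma(\xi)=\frac{(\xi;q^4)_\infty}{(q^{-2}\xi;q^4)_\infty}
=\sum_{m\ge0}\gamma_m\xi^m,\qquad
g=\frac{(q^2;q^4)_\infty}{(q^4;q^4)_\infty}.
\]
Let $\theta=v_-\ot v_+-q^{-1}v_+\ot v_-$ be the $U_1$-invariant vector of
$V\ot V$.

\begin{thm}[\cite{FR}, \cite{DJO}, \cite{DFJMN}, \cite{JM}]\label{VO}
\begin{enumerate}
\item If $|a-a'|=1$, there is a nonzero vertex operator $\Psi^{aa'}$ from $H_{a'}$
to $H_a$. It is unique up to a scalar.
\item Let $k=1$. Then $\Psi=\Psi^{10}$ can be normalized by
$\Psi_{+,0}u_0=u_1$, and
\[
(\Psi^\circ_{\ep,m}\Psi_{\ep',-m}u_0,u_0)=\gamma_m\,(v_\ep\ot v_{\ep'},\theta).
\]
\end{enumerate}
\end{thm}

\noindent{\sl Remark.}
Part (ii) is the standard two point function of type II vertex operators. As a
check of the conventions, \eqref{inter} gives
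$\Psi_{+,-1}u_0=(1+q^2)^{-1}f_0f_1u_1$. The squared norm of this vector is
$(1+q^2)^{-1}=q^2\gamma_1$.

\medskip
The set of \emph{RSOS paths} is
\[
\cP_n(a,b)=\{(a_0,\dots,a_n)\mid a_0=a,\ a_n=b,\ 0\le a_j\le k,\
|a_j-a_{j-1}|=1\}.
\]
For $p\in\cP_n(a,b)$ let $\Psi^p=\Psi^{a_0a_1}\cdots\Psi^{a_{n-1}a_n}$. This is a
tensor operator of order $n$ from $H_b$ to $H_a$.

\section{Criteria for the particle decomposition}

\subsection{The criteria}

Let $\cA$ be the algebra of operators on $H$ generated by the projections $1_a$
onto $H_a$ and the modes of all $\Psi^{aa'}$. By Lemma~\ref{adj} and
Theorem~\ref{VO}(i), it is closed under taking adjoints. For
$z\in(\C^\times)^n$ put
\[
S_z(a,b)=\{v\in W(z)\mid v\text{ has weight }a-b,\ \
e_1^{b+1}v=e_0^{k-b+1}v=0\}.
\]
Our criteria are as follows.
\begin{description}
\item[(C1)] There is a constant $C$ such that
$\|\Psi^{aa'}_{\ep,m}\|\le C(1+q^{-2m})$ for all $a,a',\ep,m$.
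\item[(C2)] $\cA u_0=H$.
\item[(C3)] $\dim S_z(a,b)\le|\cP_n(a,b)|$ for almost all $z\in\T^n$.
\end{description}

Suppose that (C1) holds. Then $\Psi^{aa'}(v)\Omega_{a'}$ is Hilbert--Schmidt.
It is nonzero for $v=v_+$, since $v_+$ generates $\Va$. We normalize the vertex
operators by
\begin{equation}\label{norm}
\|\Psi^{aa'}_{+,0}\Omega_{a'}\|=\|\Omega_{a'}\|.
\end{equation}

\begin{pro}\label{crit}
Assume {\rm(C1)}, {\rm(C2)} and {\rm(C3)}. Then
$\cF_{ab}=\bigoplus_{n\ge0}\cF^{(n)}_{ab}$. The map
\[
\phi\ot p\longmapsto\|\Omega_b\|^{-1}\pr_n\bigl(\Psi^p(\phi)\Omega_b\bigr)
\qquad(\phi\in\Va^{\ot n},\ p\in\cP_n(a,b))
\]
extends to a bounded $U$-linear map
\[
J_n:\int^\oplus_{\T^n}W(z)\ot\C^{\cP_n(a,b)}\,dz\longrightarrow\cF^{(n)}_{ab},
\]
and the restriction of $J_n$ to each chamber is unitary.
\end{pro}

The proof rests on four lemmas, in which (C1) and (C2) are assumed.

\begin{lem}\label{dense}
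The subspace $\cA\Omega_b$ is dense in $\cF$. Moreover
$\cF=\bigoplus_n\cF^{(n)}$, and every mode maps $\cF^{(n)}$ into
$\cF^{(n+1)}\oplus\cF^{(n-1)}$.
\end{lem}

\begin{lem}\label{limit}
Let $|a-a'|=|a-a''|=1$. In the weak operator topology,
\[
\lim_{N\to\infty}(\Psi^{aa''}_{+,m'-N})^\dagger\,\Psi^{aa'}_{+,m-N}
=\delta_{a'a''}\delta_{mm'}1_{a'} .
\]
\end{lem}

For $n\ge1$ put $\cK=\bigoplus_{a'=a\pm1}\cE^{a'}_{n-1}$, and define the
\emph{creation map}
\[
Z:\C[z_1^{\pm1}]\ot\cK\to\cE_n^a,\qquad
z_1^m\ot(\eta_{a'})\mapsto\sum_{a'}\Psi^{aa'}_{+,m}\eta_{a'} .
\]
We regard $R_{n-1}$ as a ring of functions of $z_2,\dots,z_n$. Then $Z$ is
$R_n$-linear by Lemma~\ref{pure}(iv).

\begin{lem}\label{abs}
The spectral measure of $\cE_n$ is carried by $T_n$ and is absolutely
continuous. The map $Z$ extends to a bounded operator on $L^2(\T)\ot\cK$.
\end{lem}

Iterating $Z$, we obtain a bounded $R_n$-linear map
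\[
\Xi_n:L^2(\T^n)\ot\C^{\cP_n(a,b)}\to\cE_n^a,\qquad
\phi\ot p\mapsto\|\Omega_b\|^{-1}\Psi^p(\phi\,v_+^{\ot n})\Omega_b ,
\]
where the formula holds for Laurent polynomials $\phi$.

\begin{lem}\label{iso}
The map $\Xi_n$ is isometric on the functions supported in a given chamber.
\end{lem}

\subsection{Proofs of the lemmas and of the proposition}

\begin{proof}[Proof of Lemma \ref{dense}]
The degree 0 part of $H_0$ is $\C u_0$. By (C2), the parts of positive degree
are spanned by vectors $Au_0$, where $A\in1_0\cA1_0$ is homogeneous and raises
the degree. So $\C u_0$ is the common kernel in $\overline H$ of $1-1_0$ and of
the adjoints of these $A$. A bounded operator commuting with $\cA$ therefore
preserves $\C u_0$, and by (C2) it is a scalar.

By the double commutant theorem, $\cA$ is $\sigma$-strongly dense in the algebra
of bounded operators on $\overline H$. Hence the closure of $\cA\Omega_b$ in $\cF$
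contains $A\Omega_b$ for every bounded $A$. It thus contains $\cF^{\fin}$, and it
equals $\cF$.

Left multiplication by a vertex operator is $U$-linear and, by (C1), preserves
$\cF$. So every mode maps $\cF_{\le n}$ into $\cF_{\le n+1}$. Since
$\Omega_b\in\cF_{\le0}$, the union of the $\cF_{\le n}$ is dense. The adjoint of a
mode is a multiple of a mode, so the image of $\cF^{(n)}$ is orthogonal to
$\cF_{\le n-2}$. It is also orthogonal to $\cF^{(n)}$, because all weights of
$\cF^{(n)}$ have the parity of $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{limit}]
Put $\Psi=\Psi^{aa'}$ and $\Psi'=(\Psi^{aa''})^\circ$. Then
\[
B_N(v'\ot v)=q^{2N}\Psi'(z^Nv')\Psi(z^{-N}v)
\]
is a tensor operator of order 2 from $H_{a'}$ to $H_{a''}$. By \eqref{circ}, the
operator in the lemma is $q^{-2m'}B_N(z^{-m'}v_-\ot z^mv_+)$. By (C1), there is a
constant $C'$ such that, for fixed $l,m$ and large $N$,
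\begin{equation}\label{BN}
\|B_N(z^lv_\ep\ot z^mv_{\ep'})\|\le C'q^{-2l}.
\end{equation}
So every sequence of values of $N$ tending to infinity has a subsequence along
which all $B_N(v)$ converge weakly. The limit $B$ is a tensor operator
satisfying \eqref{BN}. It suffices to determine $B$.

Take $b=a'$. The vectors $\eta_{l,m}=B(z^lv_+\ot z^mv_+)\Omega_b$ lie in $\cE_2$,
and $\omega_2\eta_{l,m}=\eta_{l+1,m+1}$. By \eqref{omega} and \eqref{BN},
\[
\|\eta_{l,m}\|=\|\eta_{l-j,m-j}\|\le C'q^{2j-2l}\|\Omega_b\|\longrightarrow0
\qquad(j\to\infty).
\]
So the module $\{B(v)\Omega_b\}$ does not have the weight 2. Its only weight is
then 0, and $U$ acts trivially on it. As $\Omega_b$ is invertible on $H_b$, we get
$B(e_iv)=B(f_iv)=0$ and $B(t_iv)=B(v)$. By \eqref{inter}, each $B(v)$ is
$U$-linear. Hence $B(v)=0$ if $a'\ne a''$, and $B(v)$ is a scalar if $a'=a''$.

To find the scalar, we evaluate on $\Omega_b$. The vectors
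$\Psi_{+,m}\Omega_b\in\cE_1$ are mutually orthogonal for reasons of degree. By
\eqref{omega} and \eqref{norm}, they all have norm $\|\Omega_b\|$. This gives the
value $\delta_{mm'}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{abs}]
Let $\cE_n^{\ac}$ be the space of vectors in $\cE_n$ whose spectral measure is
carried by $T_n$ and is absolutely continuous. Let $\cE_n^{\sg}$ be its orthogonal
complement. For $n=0$ we have $\cE_0^{\ac}=\cE_0$. Both spaces are stable under
$R_n$ and the $1_a$. Write $\cK=\cK^{\ac}\oplus\cK^{\sg}$ accordingly.

\emph{Step 1. $\Pi(T_n)Z$ is bounded.}
Weak convergence of bounded operators implies weak convergence of left
multiplication by them on $\cF$. So Lemma~\ref{limit} gives
\begin{equation}\label{asym}
\lim_{N\to\infty}\|Z(z_1^{-N}\phi)\|=\|\phi\|
\qquad(\phi\in\C[z_1^{\pm1}]\ot\cK),
\end{equation}
where the right side is the norm in $L^2(\T)\ot\cK$. Let $E_j$ be the $j$-th
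elementary symmetric function. Expanding $\prod_{i=1}^n(1-z_1^{-N}z_i^N)=0$, we
obtain
\[
1=\sum_{j=1}^n(-1)^{j-1}E_j(z_1^N,\dots,z_n^N)\,z_1^{-jN}.
\]
The coefficient of $z_1^{-jN}$ lies in $R_n$ and is bounded by $\binom nj$ on
$T_n$. Therefore
\[
\|\Pi(T_n)Z\phi\|\le\sum_{j=1}^n\binom nj\|Z(z_1^{-jN}\phi)\|
\longrightarrow(2^n-1)\|\phi\|\qquad(N\to\infty).
\]

Being bounded and $R_n$-linear, $\Pi(T_n)Z$ intertwines the spectral measures.
The spectral measure of $L^2(\T)\ot\cK^{\ac}$ is absolutely continuous on $T_n$.
That of $L^2(\T)\ot\cK^{\sg}$ is carried by the union of a null subset of $T_n$ and
the complement of $T_n$. Hence $\Pi(T_n)Z$ maps these two spaces into
$\cE_n^{\ac}$ and $\cE_n^{\sg}$ respectively.

\emph{Step 2. $Z$ maps $\C[z_1^{\pm1}]\ot\cK^{\ac}$ into $\Pi(T_n)\cE_n$.}
We have $Z(z_1^m\ot\eta)=\omega_n^mZ(1\ot\omega_{n-1}^{-m}\eta)$. So
$\|Z(z_1^m\ot\eta)\|\le C''\|\eta\|$ with $C''$ independent of $m$. Let
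$\eta\in\cK^{\ac}$, and let $\nu$ be the spectral measure of $Z(z_1^m\ot\eta)$. For
the power sums $\pi_N=z_1^N+\cdots+z_n^N$ we get
\[
\Bigl(\int|\pi_N|^2d\nu\Bigr)^{1/2}=\|Z(\pi_N(z_1^m\ot\eta))\|\le nC''\|\eta\|
\qquad(N\in\Z).
\]
Thus $\sum_{N\in\Z}|\pi_N(z)|^2/(1+N^2)<\infty$ for $\nu$-almost all $z$. For such
$z$, the two series
\[
\sum_{N\ge1}\pi_{\pm N}(z)t^N=\sum_{i=1}^n\frac{z_i^{\pm1}t}{1-z_i^{\pm1}t}
\]
have no pole in $|t|<1$. So all $|z_i|=1$.

Steps 1 and 2 show that
\begin{equation}\label{acs}
Z(\C[z_1^{\pm1}]\ot\cK^{\ac})\subset\cE_n^{\ac},\qquad
Z(\C[z_1^{\pm1}]\ot\cK^{\sg})\subset\cE_n^{\sg}.
\end{equation}

\emph{Step 3. $\cE_n^{\sg}=0$.}
Let $\cG^{(n)}$ and $\cS^{(n)}$ be the closures of $U\cE_n^{\ac}$ and
$U\cE_n^{\sg}$. By Lemma~\ref{pure}(i), they are orthogonal pure modules with sum
$\cF^{(n)}$. Let $\Psi$ be one of the vertex operators, and consider the
$U$-linear map
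\[
\Va\ot\cG^{(n-1)}\xrightarrow{\ \Psi\ }\cF_{\le n}\longrightarrow\cS^{(n)},
\]
where the second arrow is the orthogonal projection. By \eqref{acs} it kills the
weight $n$ space, so it is zero by Lemma~\ref{pure}(ii). In the same way
$\Psi(v)\cS^{(n-1)}$ is orthogonal to $\cG^{(n)}$. Taking adjoints in the latter
statement and using Lemma~\ref{dense}, we see that every mode maps $\cG^{(n)}$
into $\cG^{(n+1)}\oplus\cG^{(n-1)}$.

So $\bigoplus_n\cG^{(n)}$ is a closed $\cA$-stable subspace containing $\Omega_b$.
By Lemma~\ref{dense} it is $\cF$. Hence $\cE_n^{\sg}=0$ and $\Pi(T_n)=1$, and $Z$
is bounded by Step 1.
\end{proof}

\begin{proof}[Proof of Lemma \ref{iso}]
Write $z^{-\mathbf N}=z_1^{-N_1}\cdots z_n^{-N_n}$. Applying \eqref{asym} $n$
times, we get
\begin{equation}\label{iter}
\lim_{N_n\to\infty}\cdots\lim_{N_1\to\infty}\|\Xi_n(z^{-\mathbf N}\phi')\|
=\|\phi'\|
\end{equation}
for every Laurent polynomial $\phi'$ with values in $\C^{\cP_n(a,b)}$.

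Let $\phi$ be supported in a chamber. On the chamber, $z^{-\mathbf N}$ agrees with
a symmetric Borel function of modulus 1. Since $\Xi_n$ intertwines the spectral
measures, $\|\Xi_n(z^{-\mathbf N}\phi)\|=\|\Xi_n\phi\|$ for all $\mathbf N$.
Comparison with \eqref{iter} gives
\[
\bigl|\,\|\Xi_n\phi\|-\|\phi\|\,\bigr|\le(\|\Xi_n\|+1)\,\|\phi-\phi'\|
\]
for every $\phi'$. The right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
The first assertion is contained in Lemma~\ref{dense}. Fix a chamber $C$. By
Lemma~\ref{abs} and the spectral theorem,
$\cE_n^a\cong\int_C^\oplus\cM(z)\,dz$ for some measurable field $\cM(z)$. By
Lemma~\ref{pure}(iii),
\[
\cF^{(n)}_{ab}\cong\int_C^\oplus W(z)\ot\cM(z)\,dz .
\]

The generator $|u_a\rangle\langle u_b|$ has weight $a-b$ and is killed by
$e_1^{b+1}$ and $e_0^{k-b+1}$. By Lemma~\ref{filt}, its projection $w$ to
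$\cF^{(n)}_{ab}$ has the same properties and generates a dense submodule. Hence
$w(z)\in S_z(a,b)\ot\cM(z)$ for almost all $z$. So $w(z)$ lies in
$W(z)\ot\cM'(z)$, where $\cM'(z)\subset\cM(z)$ is the span of its components and
$\dim\cM'(z)\le\dim S_z(a,b)$. The direct integral of the spaces
$W(z)\ot\cM'(z)$ is a closed submodule containing $w$. Thus $\cM'(z)=\cM(z)$, and
by (C3),
\[
\dim\cM(z)\le|\cP_n(a,b)|\qquad\text{for almost all }z .
\]

By Lemma~\ref{iso}, the restriction of $\Xi_n$ to $C$ is given by a field of
isometries $\C^{\cP_n(a,b)}\to\cM(z)$. By the last inequality, they are
surjective. So this restriction is unitary, and by Lemma~\ref{pure}(iii) it
extends to a $U$-linear unitary onto $\cF^{(n)}_{ab}$. Let $J_n$ be the sum of
these unitaries over all chambers.

On $\Va^{\ot n}\ot\C^{\cP_n(a,b)}$, the map $J_n$ and the map in the proposition
are both $U$-linear. They agree with $\Xi_n$ on the weight $n$ space. Their
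difference is zero by Lemma~\ref{pure}(ii).
\end{proof}

\section{Particle decomposition of $V(\lm)\ot V(-\mu)$}

\subsection{Description of the singlet component at level 1}

In this subsection $k=1$, and $\Psi=\Psi^{10}$ is normalized as in
Theorem~\ref{VO}(ii). Let $x\in H_0$ be a unit vector, homogeneous for the
degree. Put
\begin{equation}\label{alpha}
\alpha_m=\frac{q^{-2m}}{1+q^{-2}}
\Bigl(\|\Psi_{+,-m}x\|^2+q^{-2}\|\Psi_{-,-m}x\|^2\Bigr)\ \ge0
\qquad(m\in\Z).
\end{equation}

\begin{lem}\label{sing}
There is a Laurent polynomial $r$ such that
\[
\sum_m\alpha_m\xi^m=\gamma(\xi)r(\xi),\qquad r(\xi)=r(\xi^{-1}),\qquad r(q^2)=1 .
\]
\end{lem}

\begin{proof}
Since $|u_0\rangle\langle u_0|$ generates $V(\Lm_0)\ot V(-\Lm_0)$, there is
$X\in U$ with
$|x\rangle\langle\Omega_0^{-1}x|=X^\dagger\cdot|u_0\rangle\langle u_0|$. Let $B$
be a tensor operator from $H_0$ to itself. Pairing with $B(v)\Omega_0$, we get
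\begin{equation}\label{vac}
(B(v)x,x)=(B(Xv)u_0,u_0).
\end{equation}
The identity is a tensor operator of order 0, so $X$ acts as 1 on the trivial
module.

Now take $B=\Psi^\circ\Psi$. By \eqref{circ},
$\alpha_m=(B(z_1^mz_2^{-m}\theta)x,x)/(\theta,\theta)$. Define the Laurent
polynomial
\[
Q(z_1,z_2)=(X\theta,\theta)/(\theta,\theta),
\]
where $X$ acts on $V_{z_1}\ot V_{z_2}$. Write its homogeneous part of degree 0 as
$r(z_2/z_1)$. By \eqref{vac} and Theorem~\ref{VO}(ii),
$\sum_m\alpha_m\xi^m=\gamma(\xi)r(\xi)$.

For generic $z_1,z_2$ there is an isomorphism
$V_{z_1}\ot V_{z_2}\to V_{z_2}\ot V_{z_1}$, by Theorem~\ref{CP}(i). It is
$U_1$-linear, so it multiplies the vector $\theta$ and the functional
$(\,\cdot\,,\theta)$ by the same nonzero scalar. Hence $Q$ is symmetric, and
$r(\xi)=r(\xi^{-1})$.

The functional $(\,\cdot\,,\theta)$ is $U_1$-invariant, and
\[
(e_0(v_+\ot v_+),\theta)=qz_1-q^{-1}z_2,\qquad
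(f_0(v_-\ot v_-),\theta)=qz_2^{-1}-q^{-1}z_1^{-1}.
\]
So for $z_2=q^2z_1$ it is a $U$-linear map onto the trivial module. Therefore
$Q(z_1,q^2z_1)=1$ for all $z_1$, and $r(q^2)=1$.
\end{proof}

Consider the function
\[
\kappa(\xi)=\frac{1+\xi}{1-q^4\xi}\cdot
\frac{(q^8/\xi;q^4)_\infty}{(q^6/\xi;q^4)_\infty}
=\sum_{j\in\Z}\kappa_j\xi^j\qquad(q^6<|\xi|<q^{-4}).
\]
By the $q$-binomial theorem, the second factor is
$\sum_{j\ge0}(q^6/\xi)^j\prod_{i=1}^j\frac{1-q^{4i-2}}{1-q^{4i}}$. So all
$\kappa_j\ge0$, and $\kappa_0\ge1$.

\begin{pro}[sum rule]\label{sum}
For every $l\in\Z$ and every $x$ as above,
\[
\sum_{m\in\Z}(\kappa_{l-m}+\kappa_{-l-m})\,\alpha_m
=g\,\kappa(q^2)\,(q^{2l}+q^{-2l}).
\]
\end{pro}

\begin{proof}
The product
\[
\kappa(\xi)\gamma(\xi)=
\frac{(q^8\xi;q^4)_\infty(q^8/\xi;q^4)_\infty}
{(q^6\xi;q^4)_\infty(q^6/\xi;q^4)_\infty}\cdot
\frac{1-\xi^2}{(1-q^{-2}\xi)(1-q^2\xi)}
\]
changes sign under $\xi\mapsto\xi^{-1}$. By Lemma~\ref{sing}, the differential
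\[
\zeta=(\xi^l+\xi^{-l})\,\kappa(\xi)\gamma(\xi)r(\xi)\,\frac{d\xi}{\xi}
\]
is therefore invariant under $\xi\mapsto\xi^{-1}$.

Let $I(\rho)$ be the integral of $\zeta/2\pi i$ over the circle $|\xi|=\rho$, and
take $\rho=|q|^3$. On this circle the series for $\kappa$ and $\gamma$ converge
absolutely. So $I(\rho)$ is the left side of the sum rule. The inversion
reverses orientations, so $I(\rho^{-1})=-I(\rho)$. The only poles of $\zeta$
between the two circles are $q^2$ and $q^{-2}$, and they have equal residues.
Hence $I(\rho)=-\mathop{\rm Res}_{\xi=q^2}\zeta$. Finally,
$(1-q^{-2}\xi)\gamma(\xi)\to g$ as $\xi\to q^2$, and $r(q^2)=1$.
\end{proof}

All terms of the sum rule are nonnegative. Keeping only the term $m=l$, we get
$\alpha_l\le g\kappa(q^2)(q^{2l}+q^{-2l})$, independently of $x$. The modes are
homogeneous, so \eqref{alpha} shows that they are bounded, with
\begin{equation}\label{bound}
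\|\Psi_{\ep,m}\|\le C(1+q^{-2m})\qquad(m\in\Z)
\end{equation}
for some constant $C$.

\subsection{Verification of the criteria}

We return to arbitrary $k$.

\begin{pro}\label{verify}
The conditions {\rm(C1)}, {\rm(C2)} and {\rm(C3)} hold.
\end{pro}

\begin{proof}
(C1) Let $0\le a<k$, and put $\nu=\lm_a-\Lm_0=\lm_{a+1}-\Lm_1$. This weight is
dominant. There are isometric $U$-linear embeddings
\[
j:H_a\to V(\Lm_0)\ot V(\nu),\qquad j':H_{a+1}\to V(\Lm_1)\ot V(\nu),
\]
which send the highest weight vector to the product of highest weight vectors.
Let $\Psi$ be the level 1 operator of 5.1. Then
$v\mapsto j'^{\dagger}(\Psi(v)\ot1)j$ is a vertex operator from $H_a$ to
$H_{a+1}$. Its mode $(+,0)$ sends $u_a$ to $u_{a+1}$. So it is a nonzero multiple
of $\Psi^{a+1,a}$, and it satisfies \eqref{bound}. By \eqref{circ},
$\Psi^{a,a+1}$ satisfies a bound of the same form.

(C2) The mode just considered sends $u_a$ to $u_{a+1}$. Its adjoint sends
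$u_{a+1}$ to $u_a$, by weight and degree. So the space $L=\cA u_a$ does not depend
on $a$. By \eqref{inter}, $f_i\cA\subset\cA+\cA f_i$. Since $f_1u_0=0$ and
$f_0u_k=0$, the space $L$ is stable under $f_1$ and $f_0$. It contains all $u_a$,
so $L=H$.

(C3) The function $\dim S_z(a,b)$ is upper semicontinuous for the Zariski
topology. So it is enough to prove the inequality for generic $z$. We use
induction on $n$, the case $n=0$ being clear. Put $z'=(z_2,\dots,z_n)$ and
$b'=k-b$. On $V_{z_1}\ot W(z')$, for $l\ge1$, the element $e_i^l$ acts as
$1\ot e_i^l+c_l\,e_i\ot t_i^{-1}e_i^{l-1}$ with $c_l\ne0$.

Write $z_1=s^2$ and $v=v_+\ot x+s\,v_-\ot y$, where $x$ and $y$ have weights
$a-b-1$ and $a-b+1$. The conditions $e_1^{b+1}v=e_0^{b'+1}v=0$ become
\begin{align*}
e_1^{b+1}y&=0,& c\,e_1^by+s^{-1}e_1^{b+1}x&=0,\\
e_0^{b'+1}x&=0,& c'e_0^{b'}x+s^{-1}e_0^{b'+1}y&=0,
\end{align*}
with nonzero constants $c,c'$ independent of $s$. These equations imply
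$e_1^{b+2}x=0$ and $e_0^{b'+2}y=0$, which we add to the system. At $s^{-1}=0$ the
enlarged system says that $x\in S_{z'}(a,b+1)$ and $y\in S_{z'}(a,b-1)$, where
$S_{z'}(a,-1)=S_{z'}(a,k+1)=0$. By semicontinuity, for generic $s$,
\[
\dim S_z(a,b)\le\dim S_{z'}(a,b+1)+\dim S_{z'}(a,b-1).
\]
The numbers $|\cP_n(a,b)|$ satisfy the same recursion with equality.
\end{proof}

\subsection{Explicit form of the decomposition}

Normalize the vertex operators by \eqref{norm}. For $x\in H_a$, $y\in H_b$,
$p\in\cP_n(a,b)$ and $\ep\in\{\pm\}^n$, consider the formal series
\[
G^p_\ep(x,y;z)=\|\Omega_b\|^{-1}
\bigl(\Psi^{a_0a_1}_{\ep_1}(z_1)\cdots\Psi^{a_{n-1}a_n}_{\ep_n}(z_n)\,
\Omega_by,\ x\bigr).
\]
For homogeneous $x$ and $y$, it is a monomial times a power series in the ratios
$z_{j+1}/z_j$.

\begin{thm}\label{main}
Let $0<|q|<1$ be real, $k\ge1$ and $0\le a,b\le k$.
\begin{enumerate}
\item The maps $J_n$ give a unitary isomorphism, $U$-linear on each summand,
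\[
\bigoplus_{n\ge0}\int^\oplus_{C_n}
V_{z_1}\ot\cdots\ot V_{z_n}\ot\C^{\cP_n(a,b)}\,dz
\ \xrightarrow{\ \sim\ }\ \overline{V(\lm_a)\ot V(-\lm_b)} .
\]
\item The series $G^p_\ep(x,y;z)$ converges for $|z_1|\gg\cdots\gg|z_n|$. It
continues meromorphically to $|z_1|>\cdots>|z_n|$ and has a square integrable
boundary value on $\T^n$. For these boundary values, $x,x'\in H_a$ and
$y,y'\in H_b$, we have
\[
(x',x)(y,y')=\sum_{n\ge0}\frac1{n!}\sum_{p,\ep}\int_{\T^n}
G^p_\ep(x,y;z)\,\overline{G^p_\ep(x',y';z)}\,dz .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Part (i) follows from Propositions~\ref{crit} and~\ref{verify}.

For (ii), we may assume that $x$ and $y$ are homogeneous. As there are $n!$
chambers, $J_nJ_n^\dagger=n!\,\pr_n$ on $\cF_{ab}$. Therefore
\begin{equation}\label{res}
\mathrm{id}=\sum_{n\ge0}\frac1{n!}J_nJ_n^\dagger .
\end{equation}
Let $K^p_\ep\in L^2(\T^n)$ be the complex conjugates of the components of
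$J_n^\dagger|x\rangle\langle y|$. By \eqref{res}, it suffices to show that
$K^p_\ep$ is the boundary value of $G^p_\ep$.

Let $M\subset\Va^{\ot n}$ be the $U$-submodule generated by the weight $n$ space.
It is a module over $\C[z_1^{\pm1},\dots,z_n^{\pm1}]$. By Theorem~\ref{CP}(i), the
quotient $\Va^{\ot n}/M$ is supported on the zeros of
\[
d(z)=\prod_{i<j}(1-q^2z_j/z_i)(1-q^{-2}z_j/z_i).
\]
So $d^{N}\Va^{\ot n}\subset M$ for some $N$. For $\phi\in M$, the vector
$\Psi^p(\phi)\Omega_b$ lies in $U\cE_n\subset\cF^{(n)}$. Hence
$J_n(\phi\ot p)=\|\Omega_b\|^{-1}\Psi^p(\phi)\Omega_b$. Pairing with
$|x\rangle\langle y|$, we see that $d^{N}G^p_\ep$ is the Fourier series of
$d^{N}K^p_\ep$.

Up to a monomial, $d^{N}G^p_\ep$ is thus a power series in the $z_{j+1}/z_j$ with
square summable coefficients. It converges in the unit polydisc and has the
boundary value $d^{N}K^p_\ep$. The polynomial $d$ has constant term 1 in these
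variables and has no zero on $\T^n$. Division by $d^N$ finishes the proof.
\end{proof}

Finally let $k=1$. Then there is exactly one path of each length ending at $b$.
Following \cite{JM}, we now normalize the vertex operators by
$\Psi^{10}_{+,0}u_0=u_1$ and $\Psi^{01}_{-,0}u_1=u_0$. Put
$\chi=\|\Omega_b\|^2=1/(q^2;q^4)_\infty$ and
\[
|z_1,\dots,z_n\rangle_{\ep;b}
=g^{-n/2}\chi^{-1/2}\,\Psi_{\ep_1}(z_1)\cdots\Psi_{\ep_n}(z_n)\,(-q)^D|_{H_b},
\]
where the matrix elements are analytically continued to $\T^n$. Up to the passage
from the principal to the homogeneous grading, these are the $n$-particle states
of the XXZ model in \cite[Ch.~7]{JM}.

\begin{cor}[completeness relation of Jimbo and Miwa]\label{JMcor}
On the space of Hilbert--Schmidt operators on
$\overline{V(\Lm_0)\oplus V(\Lm_1)}$,
\[
\mathrm{id}=\sum_{b=0,1}\ \sum_{n\ge0}\frac1{n!}\sum_{\ep\in\{\pm\}^n}
\int_{\T^n}|z_1,\dots,z_n\rangle_{\ep;b}\;{}_{\ep;b}\langle z_1,\dots,z_n|\;dz ,
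\]
where the bra vector is the adjoint of the ket vector.
\end{cor}

\begin{proof}
By \eqref{circ} and Theorem~\ref{VO}(ii),
$\|\Psi^{10}_{+,-N}u_0\|^2=q^{2N}\gamma_N$, which tends to $g$ as $N\to\infty$. By
Lemma~\ref{limit}, the operator $g^{-1/2}\Psi^{10}$ satisfies \eqref{norm}. So
does $g^{-1/2}\Psi^{01}$, by the diagram automorphism. Now apply
Theorem~\ref{main}(ii).
\end{proof}

\begin{ex}
Take $k=1$ and $x=y=x'=y'=u_0$ in Theorem~\ref{main}(ii). The left side is 1.
The terms with $n=0$ and $n=2$ are
\begin{gather*}
(q^2;q^4)_\infty=1-q^2-q^6+O(q^8),\\
\frac{1+q^{-2}}{2g^2}\,(q^2;q^4)_\infty\int_\T|\gamma(\xi)|^2d\xi
=q^2+q^6+O(q^8).
\end{gather*}
So the states with four or more particles contribute $O(q^8)$ to this norm.
\end{ex}

\end{document}
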